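# Micro-transitive Banach spaces are Hilbert spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Banach space is *micro-transitive* if nearby unit vectors can be mapped to each other by isometries that are close to the identity in operator norm. We prove that every micro-transitive space is isometric to a Hilbert space. This settles the norm-topology version of Mazur's rotation problem. We also prove that a separable Banach space with a transitive isometry group is isomorphic to a Hilbert space if it is $\aleph_0$-categorical, or if its isometry group is Roelcke precompact.

## 1. Introduction

Throughout, $X$ is a real Banach space of dimension at least two, $S$ is its unit sphere, and $G$ is its group of surjective linear isometries. The complex case of our results follows by restricting scalars. We write
$$G_\varepsilon=\{g\in G:\|g-I\|\le\varepsilon\}.$$

The space $X$ is *transitive* if $G$ acts transitively on $S$. Mazur's rotation problem, recorded in Banach's book [1], asks whether every separable transitive space is a Hilbert space. It is not even known whether such a space must be isomorphic to a Hilbert space; see the survey [4].

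By Effros' theorem [6], the orbit maps $G\to S$ of a separable transitive space are open for the strong operator topology. Cabello Sánchez, Dantas, Kadets, Kim, Lee and Martín [3] studied the corresponding property for the norm topology. They call $X$ **micro-transitive** if for every $\varepsilon>0$ there is $\delta>0$ such that
$$x,y\in S,\quad \|x-y\|<\delta\quad\Longrightarrow\quad y\in G_\varepsilon x .$$
The resulting question is stated as an open problem in [4, §1.6]:

> Are the Hilbert spaces the only micro-transitive Banach spaces?

### Previous results

The paper [3] also treats the weaker property of *uniform micro-semitransitivity*, in which isometries are replaced by contractions. It proves the following.

- Both properties pass to the dual, and imply uniform convexity and uniform smoothness.
- Among $L_p$-spaces, they hold only for $p=2$.
- A uniformly micro-semitransitive space is isomorphic to a Hilbert space *provided that* all its two-dimensional subspaces and quotients have the same property with a common modulus [3, Proposition 3.5].

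Refinements of the convexity and smoothness results are discussed in [4, §1.6]. Cabello Sánchez [2] studied these properties further and found non-Euclidean uniformly micro-semitransitive norms. To my knowledge, it was not known whether a micro-transitive space must be even isomorphic to a Hilbert space.

### New results

We answer the question affirmatively. One fixed value of $\varepsilon$ and one point of the sphere suffice, and separability is not needed.

**Theorem A.** *Let $\varepsilon_0=10^{-6}$. If $G_{\varepsilon_0}x$ is somewhere dense in $S$ for some $x\in S$, then the norm of $X$ comes from an inner product. In particular, every micro-transitive Banach space is a Hilbert space.*

Consequently, if $X$ is not a Hilbert space, every norm-separable subgroup of $G$ has meagre orbits in $S$. Indeed, such a subgroup is covered by countably many translates of $G_{\varepsilon_0}$.

An isomorphic conclusion holds under a much weaker hypothesis. The operator need only be a contraction, and it need only be close to the identity on one prescribed vector.

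**Theorem B.** *Suppose that $X$ has the following property.*

> **(W)** *For every $\varepsilon>0$ there is $\delta>0$ such that, for all $x,y,f\in S$ with $\|x-y\|<\delta$, some linear operator $T$ on $X$ satisfies $\|T\|\le1$, $Tx=y$ and $\|Tf-f\|\le\varepsilon$.*

*Then $X$ and $X^*$ have moduli of smoothness of power type $2$, and $X$ is isomorphic to a Hilbert space. In particular, this holds for every uniformly micro-semitransitive space.*

Following Ibarlucía and Megrelishvili [10], we call a transitive action of $G$ on $S$ *uniformly micro-transitive* if, for every strong-operator neighbourhood $V$ of $I$, there is $\delta>0$ such that $y\in Vx$ whenever $x,y\in S$ and $\|x-y\|<\delta$.

**Theorem C.** *A separable transitive Banach space is isomorphic to a Hilbert space in each of the following cases.*

1. *The action of $G$ on $S$ is uniformly micro-transitive.*
2. *$G$ is Roelcke precompact in the strong operator topology.*
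3. *For each $\varepsilon>0$, the $\varepsilon$-neighbourhoods of finitely many $G$-orbits cover $S\times S$.*

Case 3 includes all $\aleph_0$-categorical Banach spaces, and hence all Fraïssé Banach spaces in the sense of [7]; see [8, §5.2]. So the isomorphic part of Mazur's problem has a positive answer in these classes. We do not settle Mazur's problem in general, nor the isometric version of Theorem C.

### Method

The starting point is the automatic uniformity principle of [10, Propositions 4.2 and 5.7, Theorem 5.9]. Compactness of orbit spaces makes Effros' theorem uniform, and then any function controlled by the group action is uniformly continuous for the metric.

We apply this principle to finite differences of the norm, each normalized at its own scale. A difference that is nearly extremal at one point stays large along a segment of fixed length. The differences along that segment telescope, so they must be small. This gives Theorem B. In the micro-transitive case it can be iterated, and it makes the norm five times differentiable (§3).

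Two further steps give Theorem A. Logarithms of isometries near the identity turn a linear relation among derivatives of the duality map into a relation of one higher order (§4). Such logarithms are a classical tool for linear groups; compare [9]. The extra relation closes a maximum-principle argument in the style of the gradient estimate of Cheng and Yau [5] (§5).

## 2. A reduction

In §§2–5 we fix $\varepsilon=10^{-5}$. Consider two properties of a Banach space.

**(M)** There is $\delta>0$ such that $y\in G_\varepsilon x$ whenever $x,y\in S$ and $\|x-y\|<\delta$.

**(C)** Every sequence $(x_n,f_n)$ in $S\times S$ has a subsequence along which $\|x_n+rf_n\|\to\|x+rf\|$ for all $r\in\mathbb R$, for some $x,f\in S$.

**Lemma 1.** *If $X$ satisfies the hypothesis of Theorem A, then its ultrapower $X_{\mathcal U}$ along a free ultrafilter on $\mathbb N$ satisfies (M) and (C).*

*Proof.* Choose $x_0\in G_{\varepsilon_0}x$ in the interior, relative to $S$, of $\overline{G_{\varepsilon_0}x}$. Since $G_{\varepsilon_0}G_{\varepsilon_0}^{-1}\subseteq G_\varepsilon$, there is $\delta>0$ such that
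$$\{y\in S:\|y-w\|<\delta\}\subseteq\overline{G_\varepsilon w}\tag{1}$$
holds for $w=x_0$. The set $G_\varepsilon$ is invariant under conjugation, so (1) holds for all $w\in Gx_0$. By approximation it holds for all $w\in\overline{Gx_0}$. Thus $\overline{Gx_0}$ is open and closed in the connected space $S$, and (1) holds for every $w\in S$.

Two unit vectors of $X_{\mathcal U}$ at distance less than $\delta$ are represented by sequences $x_n,y_n\in S$ with $\|x_n-y_n\|<\delta$. Choose $g_n\in G_\varepsilon$ with $\|g_nx_n-y_n\|<1/n$. The isometry induced by $(g_n)$ verifies (M).

For (C), let $x_n,f_n$ be unit vectors of $X_{\mathcal U}$. The functions $\psi_n(r)=\|x_n+rf_n\|$ are $1$-Lipschitz with $\psi_n(0)=1$, so we may assume that they converge pointwise. Taking suitable coordinates of representatives, we find unit vectors $x_n',f_n'\in X$ with
$$\big|\,\|x_n'+rf_n'\|-\psi_n(r)\big|<1/n\qquad(|r|\le n).$$
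The classes of $(x_n')$ and $(f_n')$ are the required vectors. ∎

Since $X$ embeds isometrically in $X_{\mathcal U}$, it suffices to show that (M) and (C) imply the parallelogram law. **We assume (M) and (C) until the end of §5.** By (M), all orbits in $S$ are open, so $X$ is transitive.

## 3. Automatic smoothness

Let $\mathcal L_k$ be the Banach space of bounded $k$-linear forms on $X$, with $\mathcal L_0=\mathbb R$. The group $G$ acts on it isometrically by
$$(\pi_k(g)A)(f_1,\dots,f_k)=A(g^{-1}f_1,\dots,g^{-1}f_k),$$
and $\|\pi_k(g)-I\|\le k\|g-I\|$. Call $F:X\setminus\{0\}\to\mathcal L_k$ *equivariant* if
$$F(\lambda gx)=\lambda^{2-k}\pi_k(g)F(x)\qquad(\lambda>0,\ g\in G).$$

**Proposition 2.** *Let $0\le k\le4$, and let $F:X\setminus\{0\}\to\mathcal L_k$ be equivariant and locally Lipschitz. Then $F$ is Fréchet differentiable, and $DF:X\setminus\{0\}\to\mathcal L_{k+1}$ is equivariant and locally Lipschitz.*

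*Proof.* By transitivity and equivariance, there are $\Lambda,\eta>0$ such that $F$ is $\Lambda$-Lipschitz on the closed ball of radius $2\eta$ about every point of $S$. We may assume $\eta\le\varepsilon$ and $2\eta<\delta$, where $\delta$ comes from (M). Put
$$\Gamma(x;a,b)=F(x+a+b)-F(x+a)-F(x+b)+F(x).$$
This expression is symmetric in $a,b$ and satisfies
$$\Gamma(x;a+a',b)=\Gamma(x;a,b)+\Gamma(x+a;a',b).\tag{2}$$
For $0<t\le\eta$ define
$$K(t)=\sup\left\{\frac{\|\Gamma(x;a,b)\|}{\sqrt{\|a\|\|b\|}}:\ x\in S,\ 0<\|a\|,\|b\|\le t\right\}.$$
The numerator is at most $2\Lambda\min(\|a\|,\|b\|)$, so $K(t)\le2\Lambda$.

*Step 1: base points off the sphere.* We claim that
$$\|\Gamma(y;a,b)\|\le32K(t)\sqrt{\|a\|\|b\|}\quad\text{if }\big|\|y\|-1\big|\le\tfrac14\text{ and }\|a\|,\|b\|\le2t.\tag{3}$$
By (2), $\Gamma(y;a,b)$ is a sum of $16$ terms $\Gamma(y';a/4,b/4)$, with $\lambda=\|y'\|\in[\frac12,2]$. Each has norm
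$$\lambda^{2-k}\left\|\Gamma\Big(\frac{y'}\lambda;\frac a{4\lambda},\frac b{4\lambda}\Big)\right\|\le\frac{\lambda^{1-k}}4K(t)\sqrt{\|a\|\|b\|}.$$
Since $\lambda^{1-k}\le8$, (3) follows.

*Step 2: differences vary slowly.* Let $x\in S$, $\|y-x\|\le\eta$ and $\|a\|,\|b\|\le t$. We claim that
$$\|\Gamma(y;a,b)-\Gamma(x;a,b)\|\le\tfrac12K(t)\sqrt{\|a\|\|b\|}.\tag{4}$$
Put $\lambda=\|y\|$. Then $|\lambda-1|\le\varepsilon$ and $\|y/\lambda-x\|\le2\eta<\delta$. Hence $y=\lambda gx$ for some $g\in G_\varepsilon$. Set $a'=\lambda ga$ and $b'=\lambda gb$, so that
$$\|a'-a\|\le2\varepsilon\|a\|,\qquad\|b'-b\|\le2\varepsilon\|b\|.$$
Equivariance gives $\Gamma(y;a',b')=\lambda^{2-k}\pi_k(g)\Gamma(x;a,b)$. Therefore
$$\|\Gamma(y;a',b')-\Gamma(x;a,b)\|\le7\varepsilon K(t)\sqrt{\|a\|\|b\|}.$$
On the other hand, (2) gives
$$\Gamma(y;a',b')-\Gamma(y;a,b)=\Gamma(y+a;a'-a,b')+\Gamma(y+b;a,b'-b).$$
By (3), the right side has norm at most $128\sqrt\varepsilon\,K(t)\sqrt{\|a\|\|b\|}$. Since $7\varepsilon+128\sqrt\varepsilon<\frac12$, this proves (4).

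*Step 3: telescoping.* Let $x\in S$ and $0<\|a\|,\|b\|\le t$. Put $n=\lfloor\eta/\|a\|\rfloor$, so that $n\ge\eta/(2\|a\|)$. The sum
$$\sum_{j=0}^{n-1}\Gamma(x+ja;a,b)=\Gamma(x;na,b)$$
has norm at most $2\Lambda\|b\|$. Dividing by $n$ and using (4), we obtain
$$\|\Gamma(x;a,b)\|\le\frac{4\Lambda}\eta\|a\|\|b\|+\tfrac12K(t)\sqrt{\|a\|\|b\|}.$$
Thus $K(t)\le4\Lambda t/\eta+K(t)/2$, that is, $K(t)\le8\Lambda t/\eta$.

Now let $\big|\|y\|-1\big|\le\frac18$ and $0<\|b\|\le\|a\|\le\eta$. Using (2), split $a$ into $\lceil\|a\|/\|b\|\rceil$ equal parts, and apply (3) with $t=\|b\|$ to each part. With $C=512\Lambda/\eta$ this gives
$$\|\Gamma(y;a,b)\|\le C\|a\|\|b\|.\tag{5}$$
By symmetry, (5) holds whenever $\|a\|,\|b\|\le\eta$.

*Step 4: the derivative.* Fix $y$ with $\big|\|y\|-1\big|<\frac18$, and put $q_n(b)=n\big(F(y+b/n)-F(y)\big)$. For $\|b\|\le\eta$, (5) gives
$$\|F(y+b)-F(y)-q_n(b)\|=\Big\|\sum_{j=0}^{n-1}\Gamma(y;jb/n,b/n)\Big\|\le C\|b\|^2.\tag{6}$$
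For arbitrary $b$ and large $m$, apply (6) to $b/m$. This gives $\|q_m(b)-q_{mn}(b)\|\le C\|b\|^2/m$ for all $n$. Comparing $q_m$ and $q_n$ with $q_{mn}$, we see that $q_n(b)$ converges to a limit $A_yb$.

The map $A_y$ is additive, because
$$q_n(a+b)-q_n(a)-q_n(b)=n\Gamma(y;a/n,b/n)\to0.$$
Since $F$ is locally Lipschitz, $\|A_yb\|$ is at most a constant times $\|b\|$. So $A_y$ is a bounded linear map, and (6) shows that $A_y=DF(y)$. For small $a$,
$$\|(A_{y+a}-A_y)b\|=\lim_n n\|\Gamma(y;a,b/n)\|\le C\|a\|\|b\|.$$
Thus $DF$ exists and is locally Lipschitz near $S$. Homogeneity extends this to $X\setminus\{0\}$, and the chain rule gives equivariance. ∎

Let $u(x)=\frac12\|x\|^2$. Five applications of Proposition 2 show that **$u$ is of class $C^5$ on $X\setminus\{0\}$.** Write $U_k=D^ku$ for $0\le k\le5$. Each $U_k$ is equivariant and takes values in the symmetric forms. By transitivity, $\|U_k(x)\|$ is a constant multiple of $\|x\|^{2-k}$.

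## 4. Shifting linear relations

Fix $x\in S$ and $f\in X$. Define functionals
$$\alpha_j=U_{j+1}(x)(\underbrace{f,\dots,f}_{j},\,\cdot\,)\in X^*\qquad(0\le j\le4).$$
They are the derivatives at $r=0$ of $r\mapsto Du(x+rf)$. In particular, $\alpha_0$ is the norming functional of $x$.

**Lemma 3.** *If $b_0,\dots,b_3\in\mathbb R$ and $\sum_{j=0}^3b_j\alpha_j=0$, then*
$$\xi=\sum_{j=0}^3\frac{b_j}{j+1}\,\alpha_{j+1}$$
*vanishes on $\ker\alpha_0$.*

*Proof.* Let $v\in\ker\alpha_0$ be a unit vector. As $s\downarrow0$,
$$x_s:=\frac{x+sv}{\|x+sv\|}=x+sv+o(s).$$
For small $s$, choose $g_s\in G_\varepsilon$ with $g_sx=x_s$, and put
$$T_s=\log g_s=\sum_{m\ge1}\frac{(-1)^{m-1}}m(g_s-I)^m.$$
Since $\|(g_s-I)^mx\|\le\varepsilon^{m-1}\|x_s-x\|$, we have
$$\|T_sx-sv\|\le\varepsilon s+o(s).\tag{7}$$
We have no bound on $\|T_s\|/s$, and will not need one.

Let $0\le k\le4$. For $m\ge1$ put
$$E_m(s)=(\pi_k(g_s)-I)^mU_k(x)-DU_k(x)\big((g_s-I)^mx\big).$$
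Equivariance and the binomial theorem give
$$E_m(s)=\sum_{n=0}^m(-1)^{m-n}\binom mn\Big[U_k(g_s^nx)-U_k(x)-DU_k(x)(g_s^nx-x)\Big].$$
Since $\|g_s^nx-x\|\le n\|x_s-x\|$, it follows that $E_m(s)=o(s)$ for each fixed $m$.

Both $\pi_k(g_s)-I$ and $g_s-I$ have norm at most $\frac12$. So the definition of $E_m$ also gives
$$\|E_m(s)\|\le2^{1-m}\Big(\|U_k(x_s)-U_k(x)\|+\|DU_k(x)\|\,\|x_s-x\|\Big)\le C'2^{-m}s,$$
with $C'$ independent of $m$ and of small $s$. By dominated convergence, $\sum_m(-1)^{m-1}E_m(s)/m=o(s)$. In other words,
$$\big(\log\pi_k(g_s)\big)U_k(x)=DU_k(x)(T_sx)+o(s).\tag{8}$$

We now identify the left side. Let $R_i$ be the operator on $\mathcal L_k$ that inserts $T_s$ in the $i$-th argument. The $R_i$ commute, and $g_s=e^{T_s}$, so
$$\pi_k(g_s)=\exp(-R_1-\dots-R_k).$$
The exponent has norm at most $4\|T_s\|<\log2$. Hence $\log\pi_k(g_s)=-\sum_iR_i$. Evaluating (8) at $(f,\dots,f)$ yields
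$$\alpha_0(T_sx)=o(s),\qquad \alpha_k(T_sx)=-k\,\alpha_{k-1}(T_sf)+o(s)\quad(1\le k\le4).$$
Consequently
$$\xi(T_sx)=-\sum_{j=0}^3b_j\alpha_j(T_sf)+o(s)=o(s).$$

Let $\xi'\in X^*$ be a norm-preserving extension of $\xi|_{\ker\alpha_0}$. Then $\xi'-\xi$ is a multiple of $\alpha_0$, so $\xi'(T_sx)=o(s)$ as well. By (7),
$$|\xi(v)|=|\xi'(v)|\le\varepsilon\|\xi'\|.$$
Taking the supremum over unit vectors $v\in\ker\alpha_0$ gives $\|\xi'\|\le\varepsilon\|\xi'\|$. Thus $\xi'=0$. ∎

## 5. Proof of Theorem A

We first observe that the set
$$\Sigma=\big\{\big(U_2(x)(f,f),\,U_3(x)(f,f,f)\big):x,f\in S\big\}\subset\mathbb R^2$$
is compact. Given $x_n,f_n\in S$, property (C) provides a subsequence along which $\varphi_n(r)=u(x_n+rf_n)$ converges pointwise to $u(x+rf)$, for some $x,f\in S$. The derivatives of $\varphi_n$ up to order four are uniformly bounded on $[-\frac12,\frac12]$. By the Arzelà–Ascoli theorem, the convergence therefore holds in $C^3$ on that interval.

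Put
$$H=\max\{U_2(x)(f,f):x,f\in S\}.$$
We will show that $H=1$.

**Proposition 4.** *For all $x\neq0$ and $f\in S$,*
$$\|x\|\,\big|U_3(x)(f,f,f)\big|\le\sqrt{12H}\,\big(H-U_2(x)(f,f)\big).$$

*Proof.* Fix $H'>H$ and define
$$Q(x,f)=\frac{\|x\|\,|U_3(x)(f,f,f)|}{H'-U_2(x)(f,f)}\qquad(x\ne0,\ f\in S).$$
It suffices to prove $Q\le\sqrt{12H}$ and then let $H'\downarrow H$.

The function $Q$ is invariant under positive scaling of $x$. Since $\Sigma$ is compact, $Q$ attains its maximum at some $(x,f)\in S\times S$. We may assume that the maximum is positive.

For this pair, put $\varphi(r)=u(x+rf)$ and $\varphi_j=\varphi^{(j)}(0)$, and write
$$p=\varphi_1,\qquad h=\varphi_2,\qquad L=\varphi_3\ne0,\qquad z=\frac L{H'-h}.$$
Thus $\varphi_0=\frac12$ and $\max Q=|z|$. Let $\alpha_j$ be as in §4. By their definition and Euler's identity for homogeneous functions,
$$\alpha_j(f)=\varphi_{j+1},\qquad\alpha_j(x)=(2-j)\varphi_j.\tag{9}$$

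*The first-order condition.* The derivative of $\log Q(\cdot,f)$ vanishes at $x$. That is, $\alpha_0+\alpha_3/L+\alpha_2/(H'-h)=0$, or equivalently
$$\alpha_3+z\alpha_2+L\alpha_0=0.\tag{10}$$
Evaluating at $f$ gives
$$\varphi_4=-L(z+p).\tag{11}$$

*The shifted relation.* By Lemma 3 and (10), the functional $\frac14\alpha_4+\frac z3\alpha_3+L\alpha_1$ vanishes on $\ker\alpha_0$. This kernel contains $f-px$. Using (9), we get
$$\tfrac14(\varphi_5+2p\varphi_4)+\tfrac z3(\varphi_4+pL)+L(h-p^2)=0.$$
Substituting (11),
$$\frac{\varphi_5}L=\tfrac43z^2+2zp+6p^2-4h.\tag{12}$$

*The second-order condition.* The function
$$\log Q(x+rf,f)=\tfrac12\log\big(2\varphi(r)\big)+\log|\varphi'''(r)|-\log\big(H'-\varphi''(r)\big)$$
is of class $C^2$ near $r=0$ and has a maximum there. Its second derivative at $0$ is therefore nonpositive. By (11) and (12),
$$\begin{aligned}
0&\ge(h-2p^2)+\Big(\frac{\varphi_5}L-\frac{\varphi_4^2}{L^2}\Big)+\Big(\frac{\varphi_4}{H'-h}+z^2\Big)\\
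&=(h-2p^2)+\Big(\tfrac13z^2+5p^2-4h\Big)-zp\\
&=\tfrac14z^2+\tfrac1{12}(z-6p)^2-3h.
\end{aligned}$$
Hence $z^2\le12h\le12H$. ∎

*Proof of Theorem A.* Choose $x,f\in S$ with $U_2(x)(f,f)=H$. If $f=\pm x$, then $H=1$.

Otherwise the line $x+\mathbb Rf$ avoids the origin. The function
$$e(r)=H-U_2(x+rf)(f,f)\ge0$$
satisfies $e(0)=0$ and, by Proposition 4,
$$|e'(r)|\le\frac{\sqrt{12H}}{\|x+rf\|}\,e(r).$$
Gronwall's inequality gives $e\equiv0$. Hence, for some constant $p$,
$$\|x+rf\|^2=1+2pr+Hr^2\qquad(r\in\mathbb R).$$
Dividing by $r^2$ and letting $r\to\infty$ gives $H=1$ in this case too.

It follows that, for linearly independent $y,w\in X$, the function $r\mapsto u(y+rw)$ has second derivative at most $\|w\|^2$. Therefore
$$\|y+w\|^2+\|y-w\|^2\le2\|y\|^2+2\|w\|^2.$$
This also holds for dependent vectors. Replacing $(y,w)$ by $(y+w,y-w)$ gives the reverse inequality. So the parallelogram law holds, and the norm comes from an inner product by the Jordan–von Neumann theorem. ∎

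## 6. Proof of Theorem B

We now drop (M) and (C), and assume only (W). We use these classical facts.

- A uniformly smooth space is reflexive, and its dual is uniformly convex [12, §1.e].
- The unit ball of a reflexive space has a strongly exposed point [13, §5].
- A modulus of smoothness of power type $2$ implies type $2$. If $X^*$ has type $2$, then $X$ has cotype $2$ [12, §1.e].
- A space of type $2$ and cotype $2$ is isomorphic to a Hilbert space (Kwapień [11]).

*Step 1: smoothness of power type $2$.* Put
$$\sigma(y,a)=\|y+a\|+\|y-a\|-2\|y\|.$$
As a function of $a$, this is nonnegative, even and convex, and it vanishes at $0$. Let
$$\rho(t)=\sup\{\sigma(x,a):x\in S,\ \|a\|\le t\},$$
which is twice the modulus of smoothness. By convexity, the supremum may be taken over $\|a\|=t$.

Take $\delta$ from (W) for $\varepsilon=\frac14$, and put $\eta=\min(\delta/3,1/4)$. Let $x\in S$ and $0<\|a\|=t\le\eta/2$. Changing the sign of $a$ if necessary, we may assume that some norming functional of $x$ is nonnegative at $a$. Put
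$$b=2a,\qquad y_j=x+jb,\qquad n=\lfloor\eta/(2t)\rfloor.$$

Fix $0\le j\le n$. Then $\lambda=\|y_j\|\in[1,1+\eta]$ and $\|y_j/\lambda-x\|\le2\eta<\delta$. By (W), there is a contraction $T$ with $Ty_j=\lambda x$ and $\|Tb-b\|\le\|b\|/4$. The vector $b'=Tb/\lambda$ satisfies $\|b-b'\|\le\|b\|/2=t$. Since $T$ is a contraction that preserves the norm of $y_j$,
$$\sigma(y_j,b)\ge\sigma(\lambda x,Tb)=\lambda\sigma(x,b')\ge\sigma(x,b').$$
The vector $a$ is the midpoint of $b'$ and $b-b'$. Convexity therefore gives
$$\sigma(y_j,b)\ge\sigma(x,b')\ge2\sigma(x,a)-\rho(t).$$

The sum of the left sides telescopes:
$$\sum_{j=0}^n\sigma(y_j,b)=\big(\|y_{n+1}\|-\|y_n\|\big)-\big(\|y_0\|-\|y_{-1}\|\big)\le4t.$$
Since $n+1\ge\eta/(2t)$, we get $2\sigma(x,a)-\rho(t)\le8t^2/\eta$. Taking the supremum over $x$ and $a$ yields
$$\rho(t)\le8t^2/\eta.$$
In particular, $X$ is uniformly smooth and reflexive.

*Step 2: uniform convexity.* Let $x_0$ be a strongly exposed point of the unit ball. Then
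$$\limsup_n\max_\pm\|x_0\pm c_n\|\le1\quad\Longrightarrow\quad c_n\to0.\tag{13}$$
Suppose that $X$ is not uniformly convex. Then there are $x_n\in S$ and $a_n\in X$ with $\|x_n\pm a_n\|\to1$ and $\inf_n\|a_n\|>0$.

The unit circle of a normed plane has length at most $8$. So $x_n$ can be joined to $x_0$ in $S$ by at most $N$ steps of length less than $\delta$, where $N$ depends only on $\delta$. At each step apply (W) with $\varepsilon=\frac14$, taking for $f$ the normalized current image of $a_n$. The composition is a contraction $T_n$ with
$$T_nx_n=x_0,\qquad\|T_na_n\|\ge(3/4)^N\|a_n\|.$$
The vectors $c_n=T_na_n$ contradict (13).

*Step 3: the dual has (W).* Let $Jx$ be the norming functional of $x\in S$. By Steps 1 and 2, $J$ is a bijection from $S$ onto the dual sphere. Its inverse is uniformly continuous, because $X$ is uniformly convex and
$$\|x+y\|\ge2-\|Jx-Jy\|.$$

Let $\varepsilon'>0$ and $x,y,f\in S$. If $\|Jx-Jy\|$ is small enough in terms of $\varepsilon'$ alone, then (W) gives a contraction $T$ with $Ty=x$ and $\|Tf-f\|\le\varepsilon'$. The functional $T^*Jx$ has norm at most $1$ and takes the value $1$ at $y$. Hence $T^*Jx=Jy$. Moreover,
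$$\|T^*Jf+Jf\|\ge(Jf)(Tf)+1\ge2-\varepsilon'.$$
Since $X^*$ is uniformly convex, $\|T^*Jf-Jf\|$ tends to $0$ with $\varepsilon'$, uniformly in $x,y,f$. Thus $X^*$ has (W).

By Step 1, both $X$ and $X^*$ have moduli of smoothness of power type $2$. So $X$ has type $2$ and cotype $2$, and Kwapień's theorem completes the proof. ∎

## 7. Proof of Theorem C

Let $X$ be separable and transitive. With the strong operator topology, $G$ is a Polish group acting continuously on $S$. In each case we verify (W), with $T$ an isometry, and apply Theorem B.

*Case 1.* Fix $f_0\in S$ and $\varepsilon>0$. Let $\delta$ correspond to the neighbourhood
$$V=\{g\in G:\|gf_0-f_0\|<\varepsilon\}.$$
Given $x,y,f\in S$ with $\|x-y\|<\delta$, choose $h\in G$ with $hf=f_0$, and then $g\in V$ with $ghx=hy$. The isometry $T=h^{-1}gh$ is as required.

*Case 2.* By [10, Theorem 5.9], every transitive continuous isometric action of a Roelcke precompact Polish group on a Polish metric space is uniformly micro-transitive. So Case 1 applies.

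*Case 3.* We follow the compactness argument of [10]. Suppose there are $\varepsilon>0$ and $x_n,y_n,f_n\in S$, with $\|x_n-y_n\|\to0$, such that every isometry sending $x_n$ to $y_n$ moves $f_n$ by more than $\varepsilon$. This property is preserved when each triple is replaced by its image under an isometry.

The space of orbits in $S\times S$ is totally bounded. Pass to a subsequence in which the distances between consecutive orbits $G(x_n,f_n)$ are summable. After moving the triples by suitable isometries, $(x_n,f_n)$ is Cauchy, with some limit $(x,f)$. Then also $y_n\to x$.

Effros' theorem [6] says that the orbit maps of a transitive continuous action of a Polish group on a Polish space are open. So there are $g_n,h_n\to I$ in $G$ with $g_nx=x_n$ and $h_nx=y_n$. The isometries $T_n=h_ng_n^{-1}$ send $x_n$ to $y_n$, and
$$\|T_nf_n-f_n\|\le2\|f_n-f\|+\|T_nf-f\|\to0.$$
This is a contradiction. ∎

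**Remark.** The conclusion of Theorem C is isometric if $G$ is also amenable in the strong operator topology, by the usual fixed-point argument. For a suitable $c\ge1$, the inner products $q$ satisfying $\|a\|^2\le q(a,a)\le c\|a\|^2$ form a nonempty, pointwise compact, convex set on which $G$ acts continuously and affinely. A fixed point $q$ has $q(a,a)$ constant on $S$.

Tsankov has asked whether every transitive $\aleph_0$-categorical structure is micro-transitive for the metric of uniform convergence [10, Question 5.10]. By Theorem A, a positive answer would also give the isometric conclusion for all transitive $\aleph_0$-categorical Banach spaces.
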